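\documentclass[10pt]{article}

\usepackage{tikz, float}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Problem}{Problem}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\baselineskip = 15pt

\title{Undecidability of Translational Tiling of the Plane\\ with a Set of $2$ Tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recently, Demaine and Langerman showed that translational tiling of $\Z^3$ with one tile is undecidable. After their work, the decidability of translational tiling of $\Z^n$ with $k$ tiles was known for every fixed pair $(k,n)$ except $(2,2)$. This paper settles the last case: translational tiling of $\Z^2$ with a set of $2$ tiles is undecidable. The problem stays undecidable when one tile is a fixed set of four cells, and the other lies in two rows and has a fixed number of cells. These tiles are disconnected. By letting tiles cross each other at corners, we also prove undecidability for two tiles that are connected as closed subsets of the plane.
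\end{abstract}

\section{Introduction}

A \textit{tile} is a nonempty finite subset of $\Z^n$, not necessarily connected, and its elements are called \textit{cells}. A set of tiles \textit{tiles} $\Z^n$ if $\Z^n$ can be partitioned into translates of its members. We study the following problem.

\begin{Problem}[Translational tiling of $\Z^n$ with $k$ tiles]\label{pro_main}
For which fixed positive integers $k$ and $n$ can an algorithm decide whether a given set of $k$ tiles tiles $\Z^n$?
\end{Problem}

An algorithm exists for $n=1$ and every $k$ \cite{s93}. One also exists for a single tile in the plane. This is due to Beauquier and Nivat \cite{bn91} for polyominoes and to Bhattacharya \cite{b20} for arbitrary tiles.

The negative results go back to \textit{Wang's domino problem} \cite{wang61}. Its input is a finite set $W$ of unit squares with colored edges, called \textit{Wang tiles}. It asks whether a member of $W$ can be assigned to each point of $\Z^2$ so that neighbors agree in color along their common edge.

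\begin{Theorem}[\cite{b66}]\label{thm_berger}
Wang's domino problem is undecidable.
\end{Theorem}

In higher dimensions, Greenfeld and Tao proved undecidability for two tiles \cite{gt23} and then for one tile \cite{gt25}, with the dimension as part of the input and a periodic subset of the space as the region to be tiled. For fixed dimension, Yang and Zhang obtained $(k,n)=(5,3)$ and $(4,4)$ in \cite{yz24a}, and later $(3,4)$ and $(3,3)$ in \cite{yz24b,yz25b}. Kim obtained $(2,3)$ in \cite{k25b}. Building on \cite{gt25} and on an aperiodic tile in $\Z^3$ due to OpenAI \cite{oa26}, Demaine and Langerman \cite{dl26} reached $k=1$ for every $n\geq 3$. The results in fixed dimension all hold for connected tiles.

In the plane, Ollinger \cite{o09} proved undecidability for $11$ polyominoes. The number was lowered to $7$ by Yang and Zhang \cite{yz24c}, to $5$ by Kim \cite{k25a}, and to $4$ by Stade \cite{st25}. For tiles that may be disconnected, Yang and Zhang \cite{yz25a} gave another construction with $4$ tiles, and the best known result is due to the MIT--ULB CompGeom Group.

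\begin{Theorem}[\cite{mit25}]\label{thm_three}
Translational tiling of $\Z^2$ with a set of $3$ tiles is undecidable.
\end{Theorem}

This leaves two tiles in the plane, the only entry marked as open in \cite[Table 1]{dl26}. Our main result settles it.

\begin{Theorem}[Undecidability with Two Tiles]\label{thm_main}
Translational tiling of $\Z^2$ with a set of $2$ tiles is undecidable.
\end{Theorem}

Appending zero coordinates to all cells does not change whether a set of tiles admits a tiling. Neither does adding a tile that is a disjoint union of translates of the given ones. So Theorem \ref{thm_main} covers all $k\geq2$ and $n\geq 2$. Together with \cite{s93,b20,dl26}, it answers Problem \ref{pro_main} completely (see Figure \ref{fig_nk}).

\begin{Corollary}
Translational tiling of $\Z^n$ with $k$ tiles is decidable if and only if $n=1$ or $(k,n)=(1,2)$.
\end{Corollary}

\begin{figure}[H]
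\begin{center}
\begin{tikzpicture}[scale=0.8]
\fill[red!20] (0,0) rectangle (6,4);
\fill[green!20] (0,0) rectangle (6,1);
\fill[green!20] (0,1) rectangle (1,2);
\fill[red!55] (1,1) rectangle (2,2);
\draw[help lines, dashed] (0,0) grid (6,4);
\draw[->,thick] (0,0)--(6.4,0) node[right]{$k$};
\draw[->,thick] (0,0)--(0,4.4) node[above]{$n$};
\foreach \x in {1,...,6} {\node at (\x-0.5,-0.4) {\x};}
\foreach \y in {1,...,4} {\node at (-0.4,\y-0.5) {\y};}
\node at (1.5,1.5) {$\star$};
\end{tikzpicture}
\end{center}
\caption{Decidable (green) and undecidable (red) cases. The star is Theorem \ref{thm_main}.}\label{fig_nk}
\end{figure}

We strengthen Theorem \ref{thm_main} in two directions. First, almost everything about the two tiles can be fixed in advance. The input is just the distance between two fixed pieces of one tile.

\begin{Theorem}[Undecidability with Tiles of Fixed Size]\label{thm_fixed}
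There are an odd integer $p$ and finite sets $F_0,F_1\subset \Z\times\{0,1\}$ such that it is undecidable, given an integer $N\geq 3$, whether the two tiles
\[
\{0,1,p,p+1\}\times\{0\}\qquad\text{and}\qquad F_0\cup\big(F_1+(2pN,0)\big)
\]
tile $\Z^2$.
\end{Theorem}

Two rows are necessary here, since tiles that lie in one row give a one-dimensional problem. Second, call a tile $T\subset\Z^2$ \textit{corner-connected} if $T+[0,1]^2$ is a connected subset of $\mathbb{R}^2$. This is weaker than being a polyomino, whose cells must be joined through edges.

\begin{Theorem}[Undecidability with Two Corner-Connected Tiles]\label{thm_conn}
Translational tiling of $\Z^2$ with a set of $2$ corner-connected tiles is undecidable.
\end{Theorem}

Our construction uses several earlier ideas. A small tile that fills the gaps left by a large one, so that the large one needs only to avoid overlaps, appears in \cite{dl25,st25,k25b}. Kim \cite{k25b} stores information in the displacement of a single large tile, and tests it with a domino-like filler. Sets with distinct differences (Golomb rulers) are used in \cite{yz25b}. The difficulty with two tiles in the plane is that the filler must absorb the displacements of the large tile and yet be unable to tile by itself. Kim uses the third dimension for this. The new ingredient here is a filler made of two dominoes at an odd distance, which does both jobs within a single row.

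Section \ref{sec_two} proves Theorem \ref{thm_main}, using no outside result other than Theorem \ref{thm_berger}. Section \ref{sec_fixed} proves Theorem \ref{thm_fixed} by applying the same reduction to one fixed set of Wang tiles. Section \ref{sec_conn} proves Theorem \ref{thm_conn}, and Section \ref{sec_conclu} lists the questions that remain.

\section{Undecidability of Tiling the Plane with Two Tiles}\label{sec_two}

Throughout, $[a,b]$ denotes an interval of integers, and $X-X$ is the set of differences of elements of $X$.

\subsection{Encoding Wang Tiles by Integers}\label{ssec_rules}

Let
\[
V_0=\{(1,0),(2,0),(-2,1),(-1,1),(0,1),(1,1),(2,1)\}.
\]
Any two distinct cells of a rectangle of width $3$ and height $2$ differ by $\pm v$ for some $v\in V_0$. A \textit{rule system} consists of a nonempty finite alphabet $\Sigma$, a finite set $V\supseteq V_0$ of nonzero vectors in $\Z^2$, and a relation $R_v\subseteq\Sigma\times\Sigma$ for each $v\in V$, such that:
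\begin{itemize}
\item the relations $R_v$ with $v\in V_0$ are pairwise disjoint and contain no pair $(a,a)$;
\item the relations $R_v$ with $v\in V\setminus V_0$ contain every pair $(a,a)$.
\end{itemize}
A \textit{solution} is a map $t:\Z^2\to\Sigma$ with $(t(z),t(z+v))\in R_v$ for all $z\in\Z^2$ and $v\in V$. The vectors outside $V_0$ will be needed only in Section \ref{sec_fixed}.

A nonempty set $W$ of Wang tiles gives a rule system with $V=V_0$ and $\Sigma=W\times(\Z/5\Z\times\Z/2\Z)$. Let $R_v$ consist of the pairs $\big((w,\kappa),(w',\kappa+v)\big)$. For $v=(1,0)$ and $v=(0,1)$ we require in addition that the colors match when $w'$ is placed to the east of $w$ and to the north of $w$, respectively. The vectors of $V_0$ are distinct and nonzero in $\Z/5\Z\times\Z/2\Z$, so this is a rule system. The first component of a solution is a tiling by $W$. Conversely, a tiling by $W$ becomes a solution when each tile is labeled with the class of its position. So Theorem \ref{thm_main} will follow from the next proposition.

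\begin{Proposition}\label{prop_main}
From a rule system one can compute two tiles that tile $\Z^2$ if and only if the rule system has a solution.
\end{Proposition}

Fix a rule system. Put $r=4^{|\Sigma|}$, and let $\sigma$ be a bijection from $\Sigma$ to $\{4,4^2,\dots,r\}$. Define
\[
\Delta=\{\sigma(b)-\sigma(a): a\neq b\},\qquad D_v=\{\sigma(b)-\sigma(a):(a,b)\in R_v\}\quad(v\in V).
\]
These sets consist of multiples of $4$ in $[-r,r]$.

\begin{Lemma}\label{lem_sidon}
\begin{enumerate}
\item[(i)] Each element of $\Delta$ equals $\sigma(b)-\sigma(a)$ for exactly one pair $(a,b)$.
\item[(ii)] Let $X$ be a set of at least three integers, any two of which differ by an element of $\Delta$. Then $X\subseteq c+\varepsilon\sigma(\Sigma)$ for some $c\in\Z$ and $\varepsilon\in\{1,-1\}$.
\item[(iii)] Three distinct integers lie in $c+\varepsilon\sigma(\Sigma)$ for at most one pair $(c,\varepsilon)$.
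\end{enumerate}
\end{Lemma}

\begin{proof}
A linear relation among distinct powers of $4$ with coefficients in $[-3,3]$ is trivial, because its lowest nonzero coefficient would be divisible by $4$. This gives (i).

For (ii), fix $x_0\in X$, and write $x-x_0=\sigma(b_x)-\sigma(a_x)$ for every other $x\in X$. For distinct $x,y\in X\setminus\{x_0\}$, the number
\[
x-y=\sigma(b_x)+\sigma(a_y)-\sigma(a_x)-\sigma(b_y)
\]
is a difference of two values of $\sigma$. The resulting relation is trivial, so two of the four displayed terms cancel. Hence $a_x=a_y$ or $b_x=b_y$, and not both, as $x\neq y$. Now fix $x$. Suppose there were $y,y'\neq x$ with $a_y=a_x$ and $b_{y'}=b_x$. Then $a_y\neq a_{y'}$ and $b_y\neq b_{y'}$, which we have just excluded. So either all the $a_y$ equal one letter $a$, and $X\subseteq x_0-\sigma(a)+\sigma(\Sigma)$, or all the $b_y$ equal one letter $b$, and $X\subseteq x_0+\sigma(b)-\sigma(\Sigma)$.

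For (iii), let $x_i=c+\varepsilon\sigma(a_i)=c'+\varepsilon'\sigma(a_i')$ for $i=0,1,2$, and apply (i) to $x_1-x_0$ and $x_2-x_0$. If $\varepsilon=\varepsilon'$, we get $a_0=a_0'$, so $c=c'$. If $\varepsilon=-\varepsilon'$, we get $a_1=a_0'=a_2$, a contradiction.
\end{proof}

By (i) and the two conditions on a rule system, the sets $D_v$ with $v\in V_0$ are pairwise disjoint subsets of $\Delta$. For the same reasons, for all $v\in V$ and $a,b\in\Sigma$,
\begin{equation}\label{eq_code}
\sigma(b)-\sigma(a)\in D_v\iff (a,b)\in R_v .
\end{equation}

\subsection{Building Blocks}\label{ssec_bb}

List $V$ as $v^{(1)},\dots,v^{(m)}$, and put
\[
s=r+2,\qquad L=ms,\qquad T=m(L+1),\qquad M=(3T+5)L,\qquad p=2M+1 .
\]
The numbers $s$, $L$ and $M$ are even, $p$ is odd, and $3r\leq M$. All of them depend only on $|\Sigma|$ and $m$.

For $u=(u_1,u_2)\in\Z^2$ and an interval $I\subseteq[0,p-1]$, the \textit{bar} with \textit{address} $u$ and \textit{position} $I$ is
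\[
\langle u,I\rangle=\{(2pu_1+x,\,u_2): x\in I\}.
\]
The bars $S_u=\langle u,[0,p-1]\rangle$ are called \textit{segments}. The segments and their translates by $(p,0)$ partition $\Z^2$.

There are four kinds of building blocks. Each bar of a block will later be shifted to the right by an amount between $0$ and $r$. So we give each block a \textit{zone}, an interval that contains the positions of its bars after any such shifts.

\begin{itemize}
\item The \textit{anchor} is the single cell $\langle 0,\{0\}\rangle$. Its zone is $[0,r]$.

\item There are $T$ pairs $(v,\delta)$ with $v\in V$ and $\delta$ an even integer in $[-L,L]$. Number them from $1$ to $T$, and put $x_j=3jL+1$. If the $j$-th pair $(v,\delta)$ has $\delta\notin D_v$, its \textit{tester} consists of the two bars
\[
\langle 0,[x_j,x_j+1]\rangle\quad\text{and}\quad\langle v,[x_j+\delta,x_j+\delta+1]\rangle .
\]
Its zone is $[(3j-1)L+1,(3j+2)L]$. Pairs with $\delta\in D_v$ have no tester.

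\item Put $x_*=(3T+3)L+1=M-2L+1$. The \textit{wall} is the bar $\langle 0,[x_*,x_*+M+1]\rangle$. Its zone is $[x_*,x_*+M+s-1]$.

\item For $1\leq i\leq m$, the \textit{left guard} and the \textit{right guard} of $v^{(i)}$ are the bars $\langle v^{(i)},[y,y+1]\rangle$ with $y=x_*-is$ and $y=x_*+M+is$, respectively. The zone of each is $[y,y+s-1]$.
\end{itemize}

The zones are pairwise disjoint and appear in the order shown in Figure \ref{fig_zones}. The last one ends at $x_*+M+L+s-1\leq 2M=p-1$. Note also that, except for the anchor, the position of every bar is a union of pairs $\{2i-1,2i\}$.

\begin{figure}[H]
\begin{center}
\begin{tikzpicture}[scale=0.75]
\draw[fill=orange!30] (0,0) rectangle (1.6,0.8);
\draw[fill=violet!20] (1.6,0) rectangle (5,0.8);
\draw[fill=blue!15] (5,0) rectangle (7.5,0.8);
\draw[fill=gray!25] (7.5,0) rectangle (13.3,0.8);
\draw[fill=blue!15] (13.3,0) rectangle (16,0.8);
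\node at (0.8,0.4) {\small anchor};
\node at (3.3,0.4) {\small testers};
\node at (6.25,0.4) {\small left guards};
\node at (10.4,0.4) {\small wall};
\node at (14.65,0.4) {\small right guards};
\node at (0,-0.35) {\small $0$};
\node at (7.5,-0.35) {\small $x_*$};
\node at (16,-0.35) {\small $p-1$};
\end{tikzpicture}
\end{center}
\caption{The order of the zones in $[0,p-1]$ (not to scale).}\label{fig_zones}
\end{figure}

Let $E$ be the union of all the building blocks. Its bars are pairwise disjoint, because the two bars of a tester have different addresses.

\begin{Lemma}\label{lem_diff}
Let $|\delta|\leq M$. Then $E-E$ contains $(\delta,0)$. It also contains $(2pv_1+\delta,v_2)$ for every $v=(v_1,v_2)\in V$ with $\delta\notin D_v$.
\end{Lemma}

\begin{proof}
The first claim holds because the wall has $M+2$ consecutive cells. For the second, we find a cell with address $v$ and a cell with address $0$ whose positions differ by $\delta$.

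Suppose $|\delta|\leq L$. If $\delta$ is even, use the tester of $(v,\delta)$. If $\delta$ is odd, one of $\delta\pm1$ is congruent to $2$ modulo $4$. Call it $\delta'$. It lies in $[-L,L]$ and not in $D_v$, so $(v,\delta')$ has a tester. That tester realizes the differences $\delta'-1$, $\delta'$ and $\delta'+1$.

Suppose $|\delta|>L$, and let $v=v^{(i)}$. The differences between the first cell of the right guard of $v$ and the cells of the wall fill the interval $[is-1,is+M]$, which contains $[L,M]$. For the left guard they fill $[-is-M-1,-is]$, which contains $[-M,-L]$.
\end{proof}

\subsection{The Set of $2$ Tiles}

The two tiles are the \textit{encoder} $F$ and the \textit{filler} $G$:
\[
F=E\cup\big(E+(p,0)\big),\qquad G=\{0,1,p,p+1\}\times\{0\}.
\]
The first union is disjoint, since $E$ lies in the union of the segments. Every bar of $E$ other than the anchor splits into horizontal dominoes, and a domino together with its translate by $(p,0)$ is a copy of $G$. Therefore
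\begin{equation}\label{eq_split}
\text{$F$ is the disjoint union of $P=\{0,p\}\times\{0\}$ and some translates of $G$.}
\end{equation}

Figure \ref{fig_row} shows the idea. The fillers force copies of $P$ to appear all along every row, but each copy is free to slide by an even distance. That distance will record a letter of $\Sigma$.

\begin{figure}[H]
\begin{center}
\begin{tikzpicture}[scale=0.5]
\foreach \x in {0,5} {
\draw[fill=gray!20] (\x,0) rectangle (\x+2,1);
\draw[fill=orange!60] (\x+2,0) rectangle (\x+3,1);
\draw[fill=blue!15] (\x+3,0) rectangle (\x+5,1);}
\foreach \x in {10,15} {
\draw[fill=orange!60] (\x,0) rectangle (\x+1,1);
\draw[fill=gray!20] (\x+1,0) rectangle (\x+3,1);
\draw[fill=blue!15] (\x+3,0) rectangle (\x+5,1);}
\foreach \x in {0,10,20} {\draw[very thick] (\x,-0.3)--(\x,1.3);}
\foreach \x in {5,15} {\draw[dashed] (\x,-0.3)--(\x,1.3);}
\end{tikzpicture}
\end{center}
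\caption{Part of a row tiled by $P$ (orange) and $G$, drawn for $p=5$. Between two thick lines, the two pieces of the same color form one tile.}\label{fig_row}
\end{figure}

\begin{Lemma}\label{lem_row}
In any tiling of $\Z$ by $\{0,p\}$ and $\{0,1,p,p+1\}$, let $X$ be the set of left cells of the copies of $\{0,p\}$. Then $X$ is unbounded in both directions, and consecutive elements of $X$ differ by less than $3p$.
\end{Lemma}

\begin{proof}
Split each copy of $\{0,1,p,p+1\}$ into two copies of $\{0,p\}$. Let $\Pi$ be the set of left cells of all copies of $\{0,p\}$ in the resulting tiling. For every integer $y$, exactly one of $y$ and $y-p$ is in $\Pi$. So $\Pi$ has period $2p$ and has $p$ elements per period, and its maximal intervals have at most $p$ elements. Since $p$ is odd, some maximal interval $I$ has an odd number of elements.

The set $\Pi\setminus X$ is a disjoint union of pairs $\{x,x+1\}$, each contained in a maximal interval of $\Pi$. Hence each of the intervals $I+2pi$, $i\in\Z$, contains an element of $X$. The lemma follows.
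\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

\begin{proof}[Proof of Proposition \ref{prop_main}]
The tiles $F$ and $G$ are computable from the rule system. We show that they tile $\Z^2$ if and only if it has a solution.

\medskip\noindent\textit{From a solution to a tiling.} Let $t$ be a solution and put $f=\sigma\circ t$. For each $z=(z_1,z_2)\in\Z^2$, translate $E$ by $(2pz_1+f(z),z_2)$. This moves a bar $\langle u,I\rangle$ to $\langle z+u,I+f(z)\rangle$. So the segment $S_z$ receives exactly one copy of each bar $\langle u,I\rangle$ of $E$, at position $I+f(z-u)$.

Bars from different building blocks lie in different zones, so they do not overlap. The two bars of the tester of $(v,\delta)$ are dominoes that start at the odd positions $x_j+f(z)$ and $x_j+\delta+f(z-v)$. They overlap only if $f(z)-f(z-v)=\delta$. This does not happen, because $f(z)-f(z-v)\in D_v$ and $\delta\notin D_v$.

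The anchor in $S_z$ is at the even position $f(z)$. The cells on its left are uncovered and even in number. The cells on its right split into pairs with positions $\{2i-1,2i\}$, each of which is either fully covered or fully uncovered. So the uncovered part of $S_z$ can be filled with horizontal dominoes.

We have partitioned the union of the segments into translates of $E$ and horizontal dominoes. Joining each piece to its translate by $(p,0)$ gives a tiling of $\Z^2$ by $F$ and $G$.

\medskip\noindent\textit{From a tiling to a solution.} Consider a tiling of $\Z^2$ by $F$ and $G$. Let $A$ be the set of vectors $a$ such that $F+a$ is one of its tiles. Distinct elements of $A$ cannot differ by an element of
\[
F-F=(E-E)+\{(-p,0),(0,0),(p,0)\}.
\]
Since $p=2M+1$, Lemma \ref{lem_diff} has the following two consequences.
\begin{itemize}
\item[(A)] Distinct elements of $A$ in the same row are at distance more than $p+M$.
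\item[(B)] If two elements of $A$ differ by $(2pv_1+\eta p+\delta,\,v_2)$, where $v\in V$, $\eta\in\{-1,0,1\}$ and $|\delta|\leq M$, then $\delta\in D_v$.
\end{itemize}
We recover a solution in four steps.

\begin{itemize}
\item \textit{Each row of $A$ is nearly periodic.} By \eqref{eq_split}, our tiling refines to a tiling by $P$ and $G$ whose copies of $P$ are the sets $P+a$, $a\in A$. Both tiles lie in one row, so Lemma \ref{lem_row} applies to every row. Together with (A), it shows that the distance between consecutive elements of $A$ in a row is $2p+\delta$ or $3p+\delta$, with $|\delta|\leq M$. In the second case (B) gives $\delta\in D_{(1,0)}\cap D_{(2,0)}$, which is empty. So the distance is $2p+\delta$ with $\delta\in D_{(1,0)}$. In particular, it is at most $2p+r$.

\item \textit{Adjacent rows are aligned.} Let $a\in A$. By the first step, there is $a'\in A$ in the row above with $a'-a=(\eta p+\delta,1)$, where $\eta\in\{-1,0,1\}$ and $|\delta|\leq M$. If $\eta\neq0$, then (B) gives $\delta\in D_{(0,1)}\cap D_{(\eta,1)}$, which is empty. So $\eta=0$ and $\delta\in D_{(0,1)}$. The same argument applies to the row below. We can therefore list the elements of $A$ in row $j$, from left to right, as
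\[
\big(2pi+f(i,j),\,j\big),\qquad i\in\Z,
\]
in such a way that $f(0,j+1)-f(0,j)\in D_{(0,1)}$ for all $j$. By the first step, $f(i+1,j)-f(i,j)\in D_{(1,0)}$ for all $i$ and $j$. Now (B) says that, for $z\in\Z^2$ and $v\in V$,
\begin{equation}\label{eq_small}
|f(z+v)-f(z)|\leq M\quad\Longrightarrow\quad f(z+v)-f(z)\in D_v .
\end{equation}

\item \textit{All local differences are allowed.} If $f(i,j+1)-f(i,j)\in D_{(0,1)}$, then
\[
|f(i\pm1,j+1)-f(i\pm1,j)|\leq 3r\leq M,
\]
so these two differences are in $D_{(0,1)}$ by \eqref{eq_small}. By induction, $f(z+(0,1))-f(z)\in D_{(0,1)}$ for all $z$. Each $v\in V_0$ is a sum of at most three unit steps, so $|f(z+v)-f(z)|\leq 3r$. By \eqref{eq_small} again, $f(z+v)-f(z)\in D_v\subseteq\Delta$ for all $z$ and all $v\in V_0$.

\item \textit{The function $f$ encodes a solution.} On a rectangle of width $3$ and height $2$, the six values of $f$ differ pairwise by elements of $\Delta$. In particular they are distinct. By Lemma \ref{lem_sidon}, they lie in $c+\varepsilon\sigma(\Sigma)$ for a unique pair $(c,\varepsilon)$. Two such rectangles that differ by a unit step share at least three cells, so they have the same pair. Hence $f=c+\varepsilon\,\sigma\circ t$ on all of $\Z^2$, for one pair $(c,\varepsilon)$ and some $t:\Z^2\to\Sigma$.

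Any two values of $f$ now differ by at most $r$. So \eqref{eq_small} gives $f(z+v)-f(z)\in D_v$ for all $z$ and all $v\in V$. If $\varepsilon=1$, then $t$ is a solution by \eqref{eq_code}. If $\varepsilon=-1$, then \eqref{eq_code} gives $(t(z+v),t(z))\in R_v$ for all $z$ and $v$, so $z\mapsto t(-z)$ is a solution.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Given a set $W$ of Wang tiles, apply Proposition \ref{prop_main} to the rule system of $W$ from Subsection \ref{ssec_rules}. The two resulting tiles tile $\Z^2$ if and only if $W$ tiles the plane. The theorem follows from Theorem \ref{thm_berger}.
\end{proof}

\noindent\textbf{Remark 1.} By compactness, the sets of tiles that do not tile $\Z^2$ are recursively enumerable. Wang's domino problem is co-RE-complete, so the two-tile problem is co-RE-complete as well. The sets that admit a doubly periodic tiling are also recursively enumerable. Hence Theorem \ref{thm_main} implies that some pair of tiles tiles $\Z^2$ but admits no doubly periodic tiling. By \cite{b20}, no single tile has this property.

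\section{Undecidability with Tiles of Fixed Size}\label{sec_fixed}

The sizes of $F$ and $G$ are bounded in terms of $|\Sigma|$ and $|V|$, however long the vectors of $V$ are. We exploit this by fixing the Wang tiles and placing the whole input in one long vector.

\subsection{A Fixed Set of Wang Tiles}

Let $B$ be a finite alphabet. A set $X\subseteq B^{\Z}$ is an \textit{effectively closed subshift} if it consists of all sequences that avoid some recursively enumerable set of finite words. We use the following theorem of Durand, Romashchenko and Shen, proved independently by Aubrun and Sablik. We state it for Wang tiles, into which every two-dimensional subshift of finite type can be recoded.

\begin{Theorem}[{\cite[Theorem 10]{drs12}, \cite{as13}}]\label{thm_drs}
For every effectively closed subshift $X\subseteq B^{\Z}$ there are a finite set $W$ of Wang tiles and a map $\pi:W\to B$ with the following property. The images under $\pi$ of the tilings of the plane by $W$ are exactly the maps $(i,j)\mapsto x(i)$ with $x\in X$.
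\end{Theorem}

Fix a recursively enumerable, undecidable set $K$ of positive integers, and let $q_e$ be the $e$-th odd prime. Let $X\subseteq\{0,1,\#\}^{\Z}$ be the effectively closed subshift that forbids:
\begin{itemize}
\item all words of length two other than $\#0$, $01$, $10$ and $1\#$;
\item all words $\#u\#u'\#$, where $u$ and $u'$ are binary words of different lengths;
\item all words $\#u\#$, where $u$ is a binary word of length $q_e-1$ with $e\in K$.
\end{itemize}

\begin{Lemma}\label{lem_period}
The subshift $X$ contains a sequence with period $q_e$ if and only if $e\notin K$.
\end{Lemma}

\begin{proof}
If $e\notin K$, repeat the word $\#(01)^{(q_e-1)/2}$. Conversely, let $x\in X$ have period $q_e$. A sequence of $X$ without $\#$ alternates between $0$ and $1$ and has no odd period. So $\#$ occurs in $x$. By the first two rules, consecutive occurrences are at a constant distance $d>1$. This distance divides the prime $q_e$, so $d=q_e$. The third rule gives $e\notin K$.
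\end{proof}

\subsection{Proof of Theorem \ref{thm_fixed}}

\begin{proof}[Proof of Theorem \ref{thm_fixed}]
Let $W$ and $\pi$ be given by Theorem \ref{thm_drs} for this $X$, and take the rule system of $W$ from Subsection \ref{ssec_rules}. For $N\geq3$, add an eighth vector $v^{(8)}=(N,0)$ with the reflexive relation
\[
R_{(N,0)}=\big\{\big((w,\kappa),(w',\kappa')\big):\pi(w)=\pi(w')\big\}.
\]
The new rule system has a solution if and only if $W$ has a tiling whose image under $\pi$ has period $(N,0)$. This happens if and only if $X$ contains a sequence with period $N$.

Now construct $F$ and $G$ as in Section \ref{sec_two}, numbering the pairs $(v^{(i)},\delta)$ in the same way for every $N$. The number $p$, the sets $D_{v^{(i)}}$ and the positions of all bars are independent of $N$. Only the address $v^{(8)}$ depends on it. So $G$ is fixed, and $F=F_0\cup(F_1+(2pN,0))$ for fixed sets $F_0$ and $F_1$. All addresses have second coordinate $0$ or $1$, so $F_0,F_1\subset\Z\times\{0,1\}$.

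By Proposition \ref{prop_main} and Lemma \ref{lem_period}, for $N=q_e$ the two tiles tile $\Z^2$ if and only if $e\notin K$. This is undecidable.
\end{proof}

\section{Undecidability with Two Corner-Connected Tiles}\label{sec_conn}

Kim \cite{k25b} makes tiles connected in dimension $n\geq3$ by replacing every cell with a large shape that tiles space in only one way and touches many of its own translates. We follow the same plan in the plane. The required crossings are possible because a diagonal path of black cells of a checkerboard can cross a diagonal path of white cells without overlapping it.

\subsection{The Building Block}

Fix an integer $\rho\geq1$, and put $c=2\rho+2$ and $\ell=c^2/2$. The vectors $b_1=(-c,1)$ and $b_2=(1,c)$ generate the lattice
\[
\Gamma=\{(x,y)\in\Z^2: x+cy\equiv0 \pmod{c^2+1}\}.
\]
Both $H=[-\ell,\ell]\times\{0\}$ and $H'=\{0\}\times[-\ell,\ell]$ are complete sets of residues modulo $\Gamma$. So the rectangles
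\[
Q=5H+[0,4]^2\qquad\text{and}\qquad Q'=5H'+[0,4]^2
\]
are complete sets of residues modulo $5\Gamma$. Cut two \textit{holes} in the interior of $Q$,
\[
O_1=\{(5c+2,2)\},\qquad O_2=\{(-4,2),(-3,2)\},
\]
and call the rest of $Q$ the \textit{body}. Let $C$ be the union of the body and the two \textit{plugs}
\[
O_1+5b_1=\{(2,7)\},\qquad O_2+5b_2=\{(1,5c+2),(2,5c+2)\}.
\]
Then $C$ is again a complete set of residues modulo $5\Gamma$. Its components under edge adjacency are the body and the two plugs. Both plugs lie in $Q'$.

The map $\varphi(x,y)=(x+y,x-y)$ is a bijection from $\Z^2$ to the cells with even coordinate sum. It turns edge adjacency into diagonal adjacency. Our building block is the X-shaped set
\[
S=\varphi(C)\cup\big(\varphi(Q')+(1,0)\big).
\]
It is a complete set of residues modulo the lattice $\Lambda$ generated by $\lambda_1=\varphi(5b_1)$ and $\lambda_2=\varphi(5b_2)$. Under diagonal adjacency it has four components: the images of the body, of the two plugs, and of $Q'$.

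\begin{Lemma}\label{lem_rigid}
If the sets $S+a$, $a\in A$, partition $\Z^2$, then $A$ is a coset of $\Lambda$.
\end{Lemma}

\begin{proof}
Let $a\in A$. The hole $\varphi(O_i)+a$ is disjoint from $S+a$, while all its diagonal neighbors outside the hole belong to $S+a$. So a diagonal component of another copy of $S$ that meets the hole lies inside it. The first hole is therefore filled by a one-cell plug, and $a-\lambda_1\in A$. The second hole cannot be filled by two one-cell plugs, since $S$ and $S+(1,1)$ overlap. So it is filled by a two-cell plug, and $a-\lambda_2\in A$.

Let $a,a'\in A$. Since $S+\Lambda=\Z^2$, the set $S+a'$ meets $S+a+\lambda$ for some $\lambda\in\Lambda$. Take $\mu=h(\lambda_1+\lambda_2)$ with $h$ large. Then both $a'-\mu$ and $a+\lambda-\mu$ are in $A$, and the corresponding copies of $S$ meet. Hence $a'=a+\lambda$. So $A$ lies in one coset of $\Lambda$, and it must be the whole coset in order to cover $\Z^2$.
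\end{proof}

\begin{Lemma}\label{lem_touch}
If $|i|,|j|\leq\rho$, then $S\cup(S+i\lambda_1+j\lambda_2)$ is corner-connected.
\end{Lemma}

\begin{proof}
The cells $\varphi(z)$ and $\varphi(z)+(1,0)$ share an edge, and $Q'$ meets the body and both plugs. So $S$ is corner-connected. Write $ib_1+jb_2=(\alpha,\beta)$. Then $|\alpha|,|\beta|\leq\rho(c+1)\leq\ell$, so $H$ and $H'+(\alpha,\beta)$ both contain $(\alpha,0)$. Hence $Q$ and $Q'+5(\alpha,\beta)$ share a $5\times5$ square, which contains a cell of the body. Thus the two copies of $S$ touch.
\end{proof}

\subsection{Proof of Theorem \ref{thm_conn}}

\begin{proof}[Proof of Theorem \ref{thm_conn}]
Given two tiles $T_1$ and $T_2$, translate them into $[0,\rho]^2$ for some $\rho\geq1$, and define
\[
T_h^*=\bigcup_{(i,j)\in T_h}(S+i\lambda_1+j\lambda_2),\qquad h=1,2.
\]
These unions are disjoint, and they are corner-connected by Lemma \ref{lem_touch}.

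Replacing each cell $(i,j)$ by $S+i\lambda_1+j\lambda_2$ turns a tiling by $T_1$ and $T_2$ into a tiling by $T_1^*$ and $T_2^*$. Conversely, a tiling by $T_1^*$ and $T_2^*$ refines to a tiling by $S$. By Lemma \ref{lem_rigid}, after a translation this tiling consists of the sets $S+\lambda$, $\lambda\in\Lambda$. Reversing the replacement gives a tiling by $T_1$ and $T_2$. The theorem now follows from Theorem \ref{thm_main}.
\end{proof}

\noindent\textbf{Remark 2.} Theorems \ref{thm_main}, \ref{thm_fixed} and \ref{thm_conn} also hold for the corresponding unions of unit squares in $\mathbb{R}^2$, with arbitrary real translations allowed. Indeed, restricting a tiling of $\mathbb{R}^2$ to a generic translate of $\Z^2$ gives a tiling of $\Z^2$ by the same tiles.

\section{Conclusion}\label{sec_conclu}

Translational tiling of $\Z^n$ with $k$ tiles is undecidable for $(k,n)=(2,2)$. With this case, Problem \ref{pro_main} is answered for all $k$ and $n$.

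Our method does not give polyominoes. The tiles of Theorem \ref{thm_conn} cross at corners, which tiles connected through edges cannot do. For polyominoes the best bound remains Stade's $k=4$ \cite{st25}. Is translational tiling of the plane with two or three polyominoes undecidable?

The filler in Theorem \ref{thm_fixed} has four cells. A tile with one or two cells always tiles the plane by itself, so at most one cell can be saved. Is there a fixed filler with three cells for which the problem is undecidable?

\end{document}
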